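\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introproblem}[introthm]{Problem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\diag}{diag}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\acts}{\curvearrowright}

\begin{document}

\title{Cocycle superrigidity with linear and Lie targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Popa's spectral gap cocycle superrigidity theorem holds for cocycles with values in any linear algebraic group over any local field. We also determine all the Lie groups for which it holds. They include the connected ones.
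\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\acts (X,\mu)$ be a measure preserving action of a countable group on a standard probability space, and let $L$ be a Polish group. A \emph{cocycle} is a measurable map $c:\Gamma\times X\to L$ with $c(\gamma\gamma',x)=c(\gamma,\gamma'x)c(\gamma',x)$. It \emph{untwists} if, for some measurable $\phi:X\to L$, the cohomologous cocycle
\[ c^\phi(\gamma,x)=\phi(\gamma x)^{-1}c(\gamma,x)\phi(x) \]
is essentially independent of $x$, and so is a homomorphism $\Gamma\to L$. The action is \emph{$L$-superrigid} if all its $L$-valued cocycles untwist.

We say that the action satisfies \emph{condition} (P) if $\Gamma$ is generated by two infinite commuting subgroups $\Lambda$ and $H$ such that
\begin{itemize}
\item the diagonal action $\Lambda\acts X\times X$ has spectral gap,
\item $H\acts X$ is weakly mixing,
\item $\Gamma\acts X$ is s-malleable.
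\end{itemize}
The last item means that $X\times X$ has a measure preserving flow and a measure preserving involution, both commuting with $\Gamma$, such that the time one map carries the first coordinate factor onto the second, while the involution fixes the first coordinate and reverses the flow. The basic example of (P) is the Bernoulli shift $[0,1]^\Gamma$, with $\Lambda$ non-amenable and $H$ infinite. Many Gaussian and generalized Bernoulli actions are examples as well, see \cite[\S1]{Pop08}.

A Polish group is of \emph{finite type} if it embeds as a closed subgroup of the unitary group of a separable finite von Neumann algebra.

\begin{introthm}[Popa, {\cite[Theorem 1.1]{Pop08}}] \label{thm:popa}
An action satisfying \emph{(P)} is $L$-superrigid for every group $L$ of finite type.
\end{introthm}

Countable groups and compact metrizable groups are of finite type. However, a connected locally compact group of finite type is the product of a compact group and a vector group. Thus $\SL_2(\bR)$, the affine group of the line and the Heisenberg group are all out of reach. Zimmer's cocycle superrigidity theorem \cite{Zim84}, in contrast, concerns linear algebraic targets. The two theories are compared in the introductions of \cite{Pop07} and \cite{Fur07}, and the gap between them leaves the following problem.

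\begin{introproblem} \label{prob}
Does Theorem~\ref{thm:popa} hold for linear algebraic targets? For which Lie groups does it hold?
\end{introproblem}

The class of acting groups in Theorem~\ref{thm:popa} has been enlarged several times, see \cite{PS12} and \cite{TD20}, and a recent general version for von Neumann algebras is given in \cite[\S6]{NV26}. All of these concern cocycles of unitaries. For linear targets, the closest result we know is the superrigidity theorem for products of Bader and Furman \cite[Theorem 8.1]{BF13}, see also \cite{FM09}. It only asks the factors to act ergodically, but the target has to be adjoint and simple, and the cocycle must not reduce to a proper algebraic subgroup or to a bounded subgroup.

Our first result answers the first question of Problem~\ref{prob}. The cocycle is only assumed to be measurable, there is no condition on its algebraic hull, and the field may be archimedean or not, of any characteristic.

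\begin{introthm} \label{thm:lin}
Let $\mathbf{G}$ be a linear algebraic group over a local field $k$. Every action satisfying \emph{(P)} is $\mathbf{G}(k)$-superrigid.
\end{introthm}

Our second result answers the second question. Lie groups are real and second countable, and may have infinitely many components. An \emph{ergodic torus} in a Lie group $L$ is a non-trivial compact connected abelian subgroup $T$ such that conjugation by some element of $L$ restricts to an ergodic automorphism of $T$.

\begin{introthm} \label{thm:lie}
For a Lie group $L$ the following are equivalent.
\begin{enumerate}
\item $L$ has no ergodic torus.
\item Every action satisfying \emph{(P)} is $L$-superrigid.
\item The Bernoulli shift of $F_2\times\bZ$ with base $[0,1]$ is $L$-superrigid.
\end{enumerate}
These conditions hold if $L$ has finitely many connected components, and also if $L$ has a faithful continuous finite dimensional representation.
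\end{introthm}

An infinite subgroup $H<\Gamma$ is \emph{wq-normal} if $\Gamma$ is the only subgroup $\Delta\supseteq H$ that contains every $\gamma\in\Gamma$ for which $\Delta\cap\gamma^{-1}\Delta\gamma$ is infinite.

\begin{introcor} \label{cor:bern}
Let $\Gamma$ be a countable group having an infinite wq-normal subgroup with non-amenable centralizer. Let $L$ be a group $\mathbf{G}(k)$ as in Theorem~\ref{thm:lin}, or a Lie group with no ergodic torus. Then every Bernoulli shift $X_0^\Gamma$ is $L$-superrigid.
\end{introcor}

This applies to all non-amenable products of two infinite groups, to mapping class groups of closed surfaces of genus at least $2$, and to $\SL_n(\bZ)$ and $\Aut(F_n)$ for $n\geq 4$. Popa's earlier theorem \cite{Pop07} assumes relative property (T) in place of a commuting pair of subgroups. Our method needs the commuting pair, and we do not treat that setting.

The proof of Theorem~\ref{thm:popa} depends on a bi-invariant metric on the target, so we use it only after reducing to a target which has one. The reduction goes as follows. For $h\in H$, the map $c(h,\cdot)$ conjugates the $\Lambda$-cocycle $c(g,x)$ to $c(g,hx)$. Along a suitable sequence in $H$ the points $x$ and $hx$ become independent. The conjugating maps may diverge, but spectral gap forces their singular values to be constant up to tight factors. After removing these constants we can pass to a limit, and compare $c(g,x)$ with $c(g,x')$ over a measure preserving extension of $X\times X$. The idea of untwisting by such a comparison on $X\times X$ itself is due to Popa \cite[\S3]{Pop07}. We also use the familiar principle, as in \cite{Zim84} and \cite{BF13}, that an object canonically attached to $\Lambda$ is preserved by $H$.

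Cocycles which are bounded on $\Lambda$ are treated in \S\ref{sec:bdd}. Extensions and the limiting procedure are the subject of \S\ref{sec:virt}. In \S\ref{sec:lin} they are applied to irreducible cocycles and to affine cocycles. Theorems~\ref{thm:lin} and~\ref{thm:lie} are proved in \S\ref{sec:proofs}, and Corollary~\ref{cor:bern} in \S\ref{sec:bern}.

\section{Bounded cocycles} \label{sec:bdd}

All actions on probability spaces preserve the measure. Maps on such spaces are measurable, identities hold almost everywhere, and the standard measurable selection theorems are used without comment. The letter $k$ denotes a local field, and $V$ a finite dimensional $k$-vector space.

Until the end of \S\ref{ssec:prooflin}, the action $\Gamma\acts X$ satisfies (P). In particular $\Lambda$ is weakly mixing on every finite power of $X$. The diagonal action on $X\times X$ satisfies (P) too. For the spectral gap this follows from \cite[Lemma 3.2]{Pop08}, and the other two items clearly pass to products.

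\subsection{Spanning measures}

The results of this subsection are standard, cf.\ \cite[\S3.2 and \S5.2]{Zim84}. We prove them in the form that we need.

\begin{lemma} \label{lem:metric}
Let $\Delta\acts Z$ be weakly mixing. Every equivariant map from $Z$ to a separable metric space on which $\Delta$ acts by isometries is constant.
\end{lemma}

\begin{proof}
The distance between the images of $z$ and $z'$ is an invariant function on $Z\times Z$, so it is constant. By separability it is smaller than any given $\epsilon>0$ on a set of positive measure.
\end{proof}

The \emph{span} of a probability measure on $V$ is the linear span of its support. The measure is \emph{spanning} if its span is $V$. Given a cocycle $c:\Delta\times Z\to\GL(V)$, a measurable field $(\nu_z)_{z\in Z}$ of probability measures on $V$ is \emph{invariant} if $\nu_{\delta z}=c(\delta,z)\nu_z$ for all $\delta\in\Delta$.

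\begin{lemma} \label{lem:proper}
Let $L<\GL(V)$ be closed. The stabilizer in $L$ of a spanning measure is compact. If $\Delta\acts Z$ is ergodic and $c:\Delta\times Z\to L$ has an invariant field of spanning measures, then $c^\phi$ takes values in a compact subgroup for some $\phi:Z\to L$.
\end{lemma}

\begin{proof}
The spanning measures form an open set in the weak topology, and we claim that $\GL(V)$ acts properly on it. Let $\nu_i\to\nu$ and $g_i\nu_i\to\nu'$, with $\nu,\nu'$ spanning. If $(g_i)$ is unbounded, then along a subsequence $t_i^{-1}g_i\to T\neq 0$ for some scalars with $|t_i|\to\infty$. Choose a relatively compact open set $U$ with $\nu(U)>0$ whose closure misses $\ker T$. Then $\liminf\nu_i(U)>0$ while $g_iU$ leaves every compact set, contradicting the convergence of $g_i\nu_i$. Hence $(g_i)$ is bounded, and by symmetry so is $(g_i^{-1})$. This proves the claim.

Thus $L$ has compact stabilizers and closed orbits, and the orbit space is countably separated. By ergodicity an invariant field lies in a single orbit, say $\nu_z=\phi(z)\nu$. Then $c^\phi$ stabilizes $\nu$.
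\end{proof}

For a representation $\rho:\Delta\to\GL(V)$, let $V^b$ be the subspace of vectors with bounded orbit. It carries the invariant norm $\sup_\delta|\rho(\delta)v|$.

\begin{cor} \label{cor:linear}
Every $\rho(\Delta)$-invariant probability measure on $V$ is supported in $V^b$. If $\Delta\acts Z$ is weakly mixing and $f:Z\to V$ is such that $f(\delta z)-\rho(\delta)f(z)$ is independent of $z$ for every $\delta$, then $f$ is constant.
\end{cor}

\begin{proof}
For the first statement apply Lemma~\ref{lem:proper} to the span of the measure. For the second, the map $f(z)-f(z')$ on $Z\times Z$ is equivariant. It therefore takes values in $V^b$, and it is constant by Lemma~\ref{lem:metric}.
\end{proof}

\subsection{Untwisting}

In the next two lemmas $L$ is locally compact and second countable, and $c:\Gamma\times X\to L$ is a cocycle.

\begin{lemma} \label{lem:open}
Let $N\lhd L$ be open, and assume that $c$ is independent of $x$ modulo $N$. If $c$ untwists, then it is untwisted by an $N$-valued map.
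\end{lemma}

\begin{proof}
Let $c^\phi=\rho$, so that $\phi(\gamma x)=c(\gamma,x)\phi(x)\rho(\gamma)^{-1}$. Modulo $N$, this says that $\phi$ is equivariant for an action of $\Gamma$ on the countable set $L/N$. By Lemma~\ref{lem:metric}, $\phi$ takes values in one coset $Nl$. Replace $\phi$ by $\phi l^{-1}$.
\end{proof}

The following lemma is the only place where s-malleability is used.

\begin{lemma} \label{lem:sin}
Let $N<L$ be closed, and assume that $c(\gamma,x)\in Nn_\gamma$ for some elements $n_\gamma\in L$ normalizing $N$. Assume that $N$ has a basis of identity neighborhoods which are invariant under conjugation by $N$ and by all the $n_\gamma$. Then $c$ is untwisted by an $N$-valued map.
\end{lemma}

\begin{proof}
By the cocycle identity, $\tilde\Gamma=\{(\gamma,l)\mid l\in Nn_\gamma\}$ is a closed subgroup of $\Gamma\times L$. It contains $N$ as an open normal subgroup, so it has a basis of conjugation invariant identity neighborhoods. A locally compact second countable group with this property is of finite type, since its regular representation generates a finite von Neumann algebra, see \cite[13.10.5]{Dix77} and \cite{AM12}. Now apply Theorem~\ref{thm:popa} and Lemma~\ref{lem:open} to the $\tilde\Gamma$-valued cocycle $(\gamma,c(\gamma,x))$.
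\end{proof}

\begin{prop} \label{prop:bdd}
Let $L<\GL(V)$ be closed and let $c:\Gamma\times X\to L$ be a cocycle. If $c|_\Lambda$ has an invariant field of spanning measures, then $c$ untwists in $L$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:proper} we may assume that $c|_\Lambda$ takes values in a compact subgroup $K<L$. By \cite[Corollary 3.8]{Zim76} we may also assume that it is minimal, that is, no $K$-valued map conjugates it into a proper closed subgroup of $K$.

Fix $h\in H$ and put $u=c(h,\cdot)$. Since $h$ commutes with $\Lambda$,
\begin{equation} \label{eq:comm}
u(gx)=c(g,hx)\,u(x)\,c(g,x)^{-1}\qquad (g\in\Lambda).
\end{equation}
The double coset $Ku(x)K$ is thus $\Lambda$-invariant, hence constant. Write $u(x)=p(x)nq(x)$ with $p,q:X\to K$ and $n\in L$. Then
\[ p(gx)^{-1}c(g,hx)p(x)=n\cdot q(gx)c(g,x)q(x)^{-1}\cdot n^{-1}. \]
So $c(g,x)$ is conjugated inside $K$ into $K\cap n^{-1}Kn$, and $c(g,hx)$ into $K\cap nKn^{-1}$. Both cocycles are minimal, as $h$ is an automorphism of the $\Lambda$-space $X$. Therefore $n$ normalizes $K$, and $u(x)\in Kn$.

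It follows that for all $\gamma\in\Gamma$ we have $c(\gamma,x)\in Kn_\gamma$ with $n_\gamma$ normalizing $K$. The normalizer of $K$ acts by conjugation, with bounded orbits, on the linear span of $K$ in $\End(V)$. Hence it preserves a norm on this span. The balls around $1$ give a basis of invariant identity neighborhoods in $K$, and Lemma~\ref{lem:sin} applies.
\end{proof}

\section{Virtual sections} \label{sec:virt}

In this section $Z$ is either $X$ or $X\times X$, and $\zeta$ is its measure. By an \emph{extension} we always mean an extension of standard probability $\Lambda$-spaces. It need not be ergodic, and $H$ need not act on it. Countably many extensions of a given space are all factors of a single one, their relatively independent product.

\subsection{Bundles over extensions}

A \emph{bundle} over $Z$ is a pair $E=(V,c)$, where $c:\Gamma\times Z\to\GL(V)$ is a cocycle. A \emph{subbundle} is a measurable field of subspaces of $V$. We call $E$ \emph{irreducible} if $V\neq 0$ and its only $\Gamma$-invariant subbundles are $0$ and $E$.

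The restriction of $c$ to $\Lambda$ pulls back to any extension $\pi:Y\to Z$, so we may speak of $\Lambda$-invariant subbundles and sections of $E$ over $Y$. A \emph{virtual section} of $E$ is an invariant section over some extension, that is, a map $s:Y\to V$ with $s(gy)=c(g,\pi y)s(y)$ for all $g\in\Lambda$.

\begin{lemma} \label{lem:Eb}
Every bundle $E$ over $Z$ has a $\Gamma$-invariant subbundle $E^b$ with the following properties.
\begin{itemize}
\item Every virtual section takes values in $E^b$.
\item Over some extension, $E^b$ is spanned pointwise by countably many invariant sections.
\item $E^b$ is the span of a $\Lambda$-invariant field of probability measures, and it contains the span of every such field.
\end{itemize}
\end{lemma}

\begin{proof}
The span of a $\Lambda$-invariant field has constant dimension, by ergodicity. Choose such a field $\nu$ for which this dimension is maximal, and let $E^b$ be its span. Averaging $\nu$ with another invariant field shows that $E^b$ contains the span of the latter. As $H$ permutes the $\Lambda$-invariant fields, $E^b$ is $\Gamma$-invariant.

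The conditional laws of a virtual section, given $z$, form an invariant field. This proves the first item. For the second, take $Y=Z\times V^{\mathbb N}$ with the measure $\int\delta_z\otimes\nu_z^{\mathbb N}\,d\zeta(z)$, and use the coordinate maps to $V$.
\end{proof}

An irreducible bundle may become reducible over an extension. The next lemma says that it remains semisimple in a virtual sense.

\begin{lemma} \label{lem:compl}
Let $E$ be an irreducible bundle over $X$, and let $E'$ be a $\Lambda$-invariant subbundle of $E$ over an extension $Y\to X$. Then $E'$ has a $\Lambda$-invariant complement over some extension of $Y$.
\end{lemma}

\begin{proof}
Let $d$ be the least positive integer which occurs, on a set of positive measure, as the dimension of an invariant subbundle of $E$ over some extension of $X$. The set where the dimension equals $d$ is invariant. As $\Lambda$ is ergodic on $X$, this set with the normalized measure is again an extension. We thus have an extension $\pi:Y_1\to X$ and an invariant subbundle $S$ over it of constant dimension $d$.

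Let $F_x$ be the smallest subspace containing $S_y$ for almost every $y$ above $x$. Then $F$ is a non-zero $\Lambda$-invariant subbundle over $X$. For $h\in H$, the field $y\mapsto c(h,\pi y)S_y$ is an invariant subbundle over the extension $h\circ\pi:Y_1\to X$. Let $Y_0$ be the relatively independent product over $X$ of countably many copies of each of these extensions. It carries invariant subbundles $S_1,S_2,\ldots$ of dimension $d$. By independence, their sum is almost everywhere the sum of the $H$-translates of $F$. This sum is $\Gamma$-invariant, so it equals $E$.

We now work over $Y\times_XY_0$. By the choice of $d$, an invariant subbundle meets $S_i$ at almost every point either in $0$ or in all of $S_i$. At each point, take the sum of those $S_i$ which are not contained in $E'+S_1+\cdots+S_{i-1}$. This is an invariant complement of $E'$.
\end{proof}

\subsection{Limits}

A sequence of maps from $Z$ to a Polish space is \emph{tight} if the sequence of their laws is tight. The following lemma is a version of the concentration of Lipschitz functions on expanders. For the use of tightness and of strong ergodicity in the study of real cocycles, see \cite{MS80} and \cite{Sch80}.

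\begin{lemma} \label{lem:tight}
Let $f_n:Z\to\bR$ be such that $(f_n\circ g-f_n)_n$ is tight for every $g\in\Lambda$. If $t_n$ is a median of $f_n$, then $(f_n-t_n)_n$ is tight.
\end{lemma}

\begin{proof}
By spectral gap there are a finite set $\Sigma\subset\Lambda$ and $\kappa>0$ such that
\[ \zeta(A)\leq\kappa\sum_{g\in\Sigma}\zeta(A\setminus g^{-1}A)\qquad\text{whenever }\zeta(A)\leq 1/2. \]
Given $N\geq 1$, choose $M$ such that $\zeta(|f_n\circ g-f_n|>M)\leq 1/N$ for all $n$ and all $g\in\Sigma$. Fix $n$ and put $A_j=\{f_n>t_n+jM\}$. For some $0\leq j<N$ we have $\zeta(A_j\setminus A_{j+1})\leq 1/N$. Since
\[ A_j\setminus g^{-1}A_j\subseteq (A_j\setminus A_{j+1})\cup\{|f_n\circ g-f_n|>M\}, \]
we get $\zeta(A_N)\leq\zeta(A_j)\leq 2\kappa|\Sigma|/N$. The same argument applies to $-f_n$.
\end{proof}

As $H$ is weakly mixing, there is a sequence $h_n\in H$ with $\mu(A\cap h_n^{-1}B)\to\mu(A)\mu(B)$ for all measurable $A,B\subseteq X$, see \cite[Chapter 2]{KL16}. We call it a \emph{mixing sequence}. It has the same property on $X\times X$, and so do its subsequences.

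\begin{lemma} \label{lem:limit}
Let $(h_n)$ be a mixing sequence and let $P,Q$ be Polish spaces. Let $a:Z\to Q$ be a map and $f_n:Z\to P$ a tight sequence. After passing to a subsequence, there are an extension $Y\to Z\times Z$, written $y\mapsto(z,z')$, and a map $f:Y\to P$ such that for every $g\in\Lambda$
\[ \big(a(z),a(h_nz),f_n(z),f_n(gz)\big)\longrightarrow\big(a(z),a(z'),f(y),f(gy)\big)\quad\text{in law}. \]
\end{lemma}

\begin{proof}
Adding a coordinate to $Q$, we may assume that $a$ is injective. We identify $Z$ with $Q^\Lambda$, equipped with the image measure, by $z\mapsto(a(gz))_g$. Then $a$ and the action of $\Lambda$ are continuous. The maps
\[ Z\to Z\times Z\times P^\Lambda,\qquad z\mapsto\big(z,h_nz,(f_n(gz))_{g}\big) \]
are $\Lambda$-equivariant, where $\Lambda$ acts on $P^\Lambda$ by the right shift. Their laws are thus invariant, and they are tight. Let $Y$ be $Z\times Z\times P^\Lambda$ with a weak limit of a subsequence of these laws, and let $f$ be the coordinate of $P^\Lambda$ at the identity. The limit is invariant, and its image in $Z\times Z$ is $\zeta\times\zeta$ because $(h_n)$ is mixing.
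\end{proof}

\section{Linear cocycles} \label{sec:lin}

\subsection{Irreducible cocycles}

\begin{prop} \label{prop:double}
Let $(V,c)$ be an irreducible bundle over $X$. There are an extension $Y\to X\times X$, written $y\mapsto(x,x')$, and a map $u:Y\to\GL(V)$ such that
\[ u(gy)=c(g,x')\,u(y)\,c(g,x)^{-1}\qquad(g\in\Lambda). \]
\end{prop}

\begin{proof}
Identify $V$ with $k^m$. Give it the Euclidean or Hermitian norm if $k$ is archimedean, and the maximum norm otherwise. By the Cartan decomposition, every $w\in\GL_m(k)$ has the form $w_1\diag(a_1,\ldots,a_m)w_2$, where $w_1,w_2$ lie in the compact group of isometries and $|a_1|\geq\cdots\geq|a_m|$. The singular values $\sigma_i(w)=|a_i|$ satisfy $\sigma_1(w)\cdots\sigma_i(w)=\|\wedge^iw\|$.

Let $(h_n)$ be a mixing sequence and put $u_n=c(h_n,\cdot)$. The law of $c(g,h_nx)$ does not depend on $n$. Therefore \eqref{eq:comm} shows that the functions $\log\|\wedge^iu_n\|$ satisfy the hypothesis of Lemma~\ref{lem:tight}, and hence so do the functions $\log\sigma_i(u_n)$. Choose $d_{n,i}\in k^\times$ such that $|d_{n,i}|$ is the least median of $\sigma_i(u_n)$. Then $|d_{n,1}|\geq\cdots\geq|d_{n,m}|$, and the lemma gives
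\[ u_n(x)=p_n(x)\,d_n\,q_n(x),\qquad d_n=\diag(d_{n,1},\ldots,d_{n,m}), \]
where the sequences $p_n,q_n:X\to\GL_m(k)$ are tight.

Pass to a subsequence along which each ratio $d_{n,i}/d_{n,i+1}$ is bounded or tends to infinity, and absorb the bounded ratios in $p_n$. Now $\{1,\ldots,m\}$ is divided into consecutive blocks, such that $d_{n,i}=d_{n,j}$ when $i,j$ are in the same block, and $|d_{n,i}/d_{n,j}|\to\infty$ when the block of $i$ precedes that of $j$. For $g\in\Lambda$ put
\[ \alpha_n(g,x)=q_n(gx)c(g,x)q_n(x)^{-1},\qquad \alpha'_n(g,x)=p_n(gx)^{-1}c(g,h_nx)p_n(x). \]
Both sequences are tight, and $\alpha'_n=d_n\alpha_nd_n^{-1}$ by \eqref{eq:comm}. Hence $\alpha_n$ and $\alpha_n'$ have the same diagonal blocks. Moreover, the entries of $\alpha_n$ above these blocks, and the entries of $\alpha'_n$ below them, tend to $0$ in measure.

Apply Lemma~\ref{lem:limit} with $a(x)=(c(g,x))_{g\in\Lambda}$ and $f_n=(p_n,q_n)$. We obtain an extension $Y\to X\times X$ and maps $p,q:Y\to\GL_m(k)$ such that the $\Lambda$-cocycles
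\[ q(gy)c(g,x)q(y)^{-1}\qquad\text{and}\qquad p(gy)^{-1}c(g,x')p(y) \]
are block lower triangular and block upper triangular respectively, with the same diagonal blocks. Each of the coordinates $x$ and $x'$ makes $Y$ an extension of $X$. By Lemma~\ref{lem:compl}, after replacing $Y$ by an extension, all the members of the two invariant flags have invariant complements. Both cocycles are then cohomologous over $Y$ to their common block diagonal part. Thus $c(g,x)$ and $c(g,x')$ are cohomologous over $Y$, as required.
\end{proof}

\begin{prop} \label{prop:irr}
If $(V,c)$ is an irreducible bundle over $X$, then $c$ untwists in $\GL(V)$.
\end{prop}

\begin{proof}
Consider the bundle $E$ over $X\times X$ with fiber $\End(V)$ and cocycle
\[ T\mapsto c(\gamma,x')\,T\,c(\gamma,x)^{-1}, \]
and put $S=E^b$. The spaces $S_{x,x'}$ have constant dimension, and they contain invertible elements by Proposition~\ref{prop:double}. We proceed in three steps.

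\medskip
\noindent{\bf Step 1:} We may assume that $S_{x,x'}$ is a fixed subalgebra $A$ of $\End(V)$.

Let $s_1,s_2,\ldots$ be invariant sections spanning $S$ over an extension $Y$. For a random triple $(x,x',x'')\in X^3$, choose $y_1\in Y$ above $(x,x')$ and $y_2\in Y$ above $(x',x'')$, independently and according to the conditional measures. The resulting $\Lambda$-space is an extension of $X\times X$ via $(x,x'')$, and the products $s_j(y_2)s_i(y_1)$ are invariant sections of $E$ over it. Hence
\begin{equation} \label{eq:compose}
S_{x',x''}S_{x,x'}\subseteq S_{x,x''}\qquad\text{for almost every }(x,x',x'').
\end{equation}
Fix a point $x_0$ which is typical in the sense of Fubini's theorem, and select invertible elements $\phi(x)\in S_{x_0,x}$. Put
\[ B_x=\phi(x)^{-1}S_{x_0,x},\qquad S'_{x,x'}=\phi(x')^{-1}S_{x,x'}\phi(x). \]
All these spaces have the same dimension. We have $1\in B_x$, and $S'_{x,x'}B_x\subseteq B_{x'}$ by \eqref{eq:compose}. So $S'_{x,x'}=B_{x'}$. Then $B_{x'}B_x\subseteq B_{x'}$, which gives $B_x=B_{x'}$. Thus $B_x$ is a constant subspace $A$, with $1\in A$ and $AA\subseteq A$. Replacing $c$ by $c^\phi$ replaces $S$ by $S'=A$.

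\medskip
\noindent{\bf Step 2:} The cocycle $c$ normalizes $A$, and $A$ is semisimple.

Since $S$ is $\Gamma$-invariant, $c(\gamma,x')Ac(\gamma,x)^{-1}=A$. Therefore
\begin{equation} \label{eq:units}
c(\gamma,x')c(\gamma,x)^{-1}\in A\cap\GL(V)=A^\times,
\end{equation}
and consequently $c(\gamma,x)$ normalizes $A$. It then normalizes the radical $J$ of $A$, so $JV$ is a $\Gamma$-invariant subbundle of $(V,c)$. It is proper, since $J$ is nilpotent. By irreducibility $JV=0$, that is $J=0$.

\medskip
\noindent{\bf Step 3:} Untwisting.

Let $\bar c:\Gamma\times X\to\Aut_k(A)$ be given by conjugation by $c$. Take $u$ as in Proposition~\ref{prop:double} and sections $s_i$ spanning $S$, all defined over one extension. The maps $u^{-1}s_i$ are virtual sections of the bundle $(A,\bar c)$ over $X$, and they span $A$. By Lemma~\ref{lem:Eb}, $\bar c|_\Lambda$ has an invariant field of spanning measures. By Proposition~\ref{prop:bdd}, $\bar c$ untwists in the closed subgroup $\Aut_k(A)$ of $\GL(A)$.

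The center $C$ of $A$ is a finite product of finite field extensions of $k$, so $\Aut_k(C)$ is finite. By the Skolem--Noether theorem, $\Inn(A)$ is the kernel of $\Aut_k(A)\to\Aut_k(C)$, and thus it is open. By \eqref{eq:units} and Lemma~\ref{lem:open}, $\bar c$ is untwisted by a map to $\Inn(A)$. Lift this map to $A^\times$ and conjugate $c$ by the lift. Now \eqref{eq:units} still holds, and $\bar c$ is independent of $x$. So the elements in \eqref{eq:units} lie in $C^\times$. In other words, $c(\gamma,x)\in C^\times n_\gamma$ for some $n_\gamma$ normalizing $A$. The $n_\gamma$ act on the abelian group $C^\times$ through a finite group, and Lemma~\ref{lem:sin} completes the proof.
\end{proof}

\subsection{Affine cocycles}

Fix a representation $\rho:\Gamma\to\GL(V)$. For a $V$-valued map $F$ we write
\[ \partial_\gamma F(z)=F(\gamma z)-\rho(\gamma)F(z). \]
We call $b:\Gamma\times X\to V$ a \emph{cocycle modulo constants} if
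\[ b(\gamma\gamma',x)-b(\gamma,\gamma'x)-\rho(\gamma)b(\gamma',x) \]
is independent of $x$ for all $\gamma,\gamma'$. The constants are allowed in order to handle non-split extensions of Lie groups.

\begin{prop} \label{prop:aff}
For every cocycle modulo constants $b$ there is $f:X\to V$ such that $b(\gamma,x)-\partial_\gamma f(x)$ is independent of $x$ for all $\gamma\in\Gamma$.
\end{prop}

If the proposition holds for a subrepresentation $V'$ and for $V/V'$, then it holds for $V$. Indeed, after subtracting a coboundary and constants, $b$ takes values in $V'$. So we assume for the rest of this subsection that $\rho$ is irreducible. Then $\rho|_\Lambda$ is semisimple by Clifford's theorem. The space $V^b$ of vectors with bounded $\Lambda$-orbit is $\Gamma$-invariant, hence it is $0$ or $V$.

Put $Z=X\times X$ and $\beta(\gamma,(x,x'))=b(\gamma,x)-b(\gamma,x')$. This map satisfies the cocycle identity exactly, with no constants. For $g\in\Lambda$ and $h\in H$, comparing $\beta(gh,\cdot)$ with $\beta(hg,\cdot)$ gives
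\begin{equation} \label{eq:affcomm}
\partial_g\big(\beta(h,\cdot)\big)(z)=\beta(g,hz)-\rho(h)\beta(g,z).
\end{equation}
Choose a mixing sequence $(h_n)$ and scalars $\lambda_n\in k^\times$ such that
\[ \lambda_n^{-1}\big(1,\rho(h_n)\big)\longrightarrow (s,T)\neq(0,0)\quad\text{in }k\times\End_\Lambda(V). \]
This is possible by the local compactness of $k$. Put $W_n=\lambda_n^{-1}\beta(h_n,\cdot)$. By \eqref{eq:affcomm},
\begin{equation} \label{eq:W}
\partial_gW_n(z)-s\beta(g,h_nz)+T\beta(g,z)\longrightarrow 0\quad\text{in measure}\qquad(g\in\Lambda).
\end{equation}
In particular, $(\partial_gW_n)_n$ is tight.

\begin{lemma} \label{lem:Wtight}
The sequence $(W_n)$ has a tight subsequence.
\end{lemma}

\begin{proof}
The functions $\log(1+|W_n|)$ satisfy the hypothesis of Lemma~\ref{lem:tight}. So we are done unless their medians tend to infinity. Assume that they do. Choose $m_n\in k^\times$ with $\log|m_n|$ at bounded distance from these medians, and put $U_n=m_n^{-1}W_n$. By Lemma~\ref{lem:tight}, along a subsequence the laws of $U_n$ converge to a probability measure $\nu$ on $V$ with $\nu(\{0\})=0$. Since $\partial_gU_n\to 0$ in measure for $g\in\Lambda$, the measure $\nu$ is $\rho(\Lambda)$-invariant. By Corollary~\ref{cor:linear}, $V^b\neq 0$. Thus $V^b=V$, and we may take the norm to be $\Lambda$-invariant.

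Now $|U_n|\circ g-|U_n|\to 0$ in measure for all $g\in\Lambda$. Spectral gap, applied to the bounded functions $\arctan|U_n|$, shows that $|U_n|$ converges in measure to a constant $r$. We have $0<r<\infty$ by the properties of $\nu$. But $U_n$ has the form $U_n(x,x')=v_n(x)-v_n(x')$. Hence for every $N$, and $n$ large, there are $x_1,\ldots,x_N\in X$ such that the mutual distances of the vectors $v_n(x_i)$ all lie in $[r/2,2r]$. For large $N$ this contradicts the compactness of closed balls in $V$.
\end{proof}

\begin{lemma} \label{lem:virtcob}
There are an extension $Y\to Z$, written $y\mapsto z$, and a map $F:Y\to V$ such that $\beta(g,z)=\partial_gF(y)$ for all $g\in\Lambda$.
\end{lemma}

\begin{proof}
Let $I$ be the set of $R\in\End_\Lambda(V)$ such that $R\beta|_\Lambda$ is a coboundary over some extension of $Z$. We have to show that $1\in I$. Clearly $I$ is a left ideal. If $R\in I$ and $h\in H$, then $R\beta(g,hz)$ is also a coboundary over an extension, obtained by composing the factor map with $h^{-1}$. By \eqref{eq:affcomm} we get $I\rho(h)\subseteq I$.

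We claim that $I\neq 0$. By Lemmas~\ref{lem:Wtight} and~\ref{lem:limit} and by \eqref{eq:W}, there are an extension $Y\to Z\times Z$ and a map $W:Y\to V$ with
\[ \partial_gW(y)=s\beta(g,z')-T\beta(g,z)\qquad(g\in\Lambda). \]
Write $z=(x_1,x_2)$ and $z'=(x_3,x_4)$. Form the relatively independent product of two copies of $Y$ over the factor $(x_2,x_3,x_4)$, with points $(y,\tilde y)$. The pair $(x_1,\tilde x_1)$ has law $\mu\times\mu$, so it makes this product an extension of $Z$. The coboundary of $W(\tilde y)-W(y)$ is
\[ T\beta(g,(x_1,x_2))-T\beta(g,(\tilde x_1,x_2))=T\beta(g,(x_1,\tilde x_1)). \]
Hence $T\in I$. Doubling $x_3$ instead of $x_1$ shows that the scalar $s$ is in $I$. As $(s,T)\neq(0,0)$, the claim follows.

The common kernel of the elements of $I$ is a proper subspace of $V$. It is invariant under $\Lambda$ and under $H$, so it is $0$. Thus there are $R_1,\ldots,R_m\in I$ such that $(R_1,\ldots,R_m):V\to V^m$ is injective. Since $\rho|_\Lambda$ is semisimple, this map has a $\Lambda$-equivariant left inverse. That is, $1=\sum R_i'R_i$ with $R_i'\in\End_\Lambda(V)$. So $1\in I$.
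\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:aff}]
We first find $F_0:Z\to V$ such that $\beta(\gamma,\cdot)-\partial_\gamma F_0$ is constant for every $\gamma\in\Gamma$. Let $Y$ and $F$ be as in Lemma~\ref{lem:virtcob}.

\medskip
\noindent{\bf Case 1:} $V^b=0$.

By Corollary~\ref{cor:linear}, every $\Lambda$-equivariant map from a probability $\Lambda$-space to $V$ vanishes. Applying this to $F(y)-F(\tilde y)$ on $Y\times_ZY$, we see that $F$ descends to a map $F_0$ on $Z$. The cocycle $\beta'=\beta-\partial F_0$ vanishes on $\Lambda$. By \eqref{eq:affcomm} for $\beta'$, the map $\beta'(h,\cdot)$ is $\Lambda$-equivariant for every $h\in H$, so it vanishes too.

\medskip
\noindent{\bf Case 2:} $V^b=V$.

Consider the bundle $E$ over $Z$ with fiber $V\oplus k$ and cocycle
\[ \begin{pmatrix}\rho(\gamma)&\beta(\gamma,z)\\0&1\end{pmatrix}. \]
The normalized Haar measure on the unit ball of a $\Lambda$-invariant norm on $V$ is invariant, so $V\subseteq E^b$. Also, $(F,1)$ is a virtual section. Hence $E^b=E$. By Proposition~\ref{prop:bdd}, applied to $\Gamma\acts Z$, this cocycle is untwisted by a map $\phi$ from $Z$ to the affine group of $V$. The linear part $M$ of $\phi$ satisfies $M(\gamma z)=\rho(\gamma)M(z)\rho'(\gamma)^{-1}$ for some representation $\rho'$. So $M$ is constant by Corollary~\ref{cor:linear}. Multiplying $\phi$ on the right by a constant, we may assume that $M=1$. We let $F_0$ be the translation part of $\phi$.

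\medskip
It remains to descend to $X$. Put
\[ D(x,x',x'')=F_0(x,x')+F_0(x',x'')-F_0(x,x''). \]
The same expression formed with $\beta(\gamma,\cdot)$ in place of $F_0$ vanishes. So $\partial_\gamma D$ is constant for every $\gamma$, and $D$ is constant by Corollary~\ref{cor:linear}. For a typical $x''$ and $f=F_0(\cdot,x'')$ we get $F_0(x,x')=f(x)-f(x')+D$. Therefore $b'=b-\partial f$ has the property that $b'(\gamma,x)-b'(\gamma,x')$ is constant on $X\times X$. Hence $b'(\gamma,\cdot)$ is constant.
\end{proof}

\section{Proofs of the main theorems} \label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:lin}} \label{ssec:prooflin}

We first treat cocycles $c:\Gamma\times X\to\GL(V)$, by induction on $\dim V$. If $(V,c)$ is irreducible we apply Proposition~\ref{prop:irr}. Otherwise there is a proper non-zero invariant subbundle, which has constant dimension by ergodicity. After a measurable change of basis, $c$ is block triangular. By induction we may assume that
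\[ c(\gamma,x)=\begin{pmatrix}\rho_1(\gamma)&B(\gamma,x)\\0&\rho_2(\gamma)\end{pmatrix} \]
for some representations $\rho_1,\rho_2$. Then $b(\gamma,x)=B(\gamma,x)\rho_2(\gamma)^{-1}$ is a cocycle for the representation $R\mapsto\rho_1(\gamma)R\rho_2(\gamma)^{-1}$. Conjugating $c$ by $\left(\begin{smallmatrix}1&f\\0&1\end{smallmatrix}\right)$ replaces $b$ by $b-\partial f$. So $c$ untwists by Proposition~\ref{prop:aff}.

Now let $\mathbf G$ be a $k$-subgroup of $\GL_m$ and let $c$ take values in $\mathbf G(k)$. By the above, $c^\phi=\rho$ is a homomorphism for some $\phi:X\to\GL_m(k)$. By Chevalley's theorem \cite[Theorem 4.27]{Mil17}, $\mathbf G$ is the stabilizer of a line $kw$ in a finite dimensional $k$-representation of $\GL_m$. Let $\chi$ be the character by which $\mathbf G(k)$ acts on this line. The one dimensional case gives a map $a:X\to k^\times$ and a homomorphism $\theta:\Gamma\to k^\times$ with
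\[ \chi(c(\gamma,x))=a(\gamma x)\theta(\gamma)a(x)^{-1}. \]
The map $v(x)=a(x)\phi(x)^{-1}w$ satisfies $v(\gamma x)=\theta(\gamma)^{-1}\rho(\gamma)v(x)$. It is constant by Corollary~\ref{cor:linear}. Hence, for a typical $x_0$, the map $\phi(x)\phi(x_0)^{-1}$ takes values in $\mathbf G(k)$, and it untwists $c$. \qed

\subsection{Proof of Theorem~\ref{thm:lie}}

Recall that an automorphism of a torus $T$ is ergodic iff no non-trivial character of $T$ has a finite orbit, iff none of its eigenvalues on $\pi_1(T)\otimes\bQ$ is a root of unity.

We start with the last sentence of the theorem. Assume that $l\in L$ normalizes a non-trivial torus $T$ and acts ergodically on it. In any continuous finite dimensional representation of $L$, the element $l$ permutes the finitely many weights of $T$. So $T$ acts trivially, and the representation is not faithful. Taking the adjoint representation, we see that $T$ is central in the identity component $L^0$. Hence no positive power of $l$ lies in $L^0$, and $L$ has infinitely many components.

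\begin{lemma} \label{lem:series}
Let $L$ be a Lie group with no ergodic torus. There are closed normal subgroups $L=N_0\supseteq N_1\supseteq\cdots\supseteq N_r=\{e\}$ such that each $N_i/N_{i+1}$ is one of the following.
\begin{enumerate}
\item[(a)] A discrete group.
\item[(b)] A torus on which $L$ acts through a finite group.
\item[(c)] A vector group $\bR^m$.
\item[(d)] A connected semisimple group with trivial center.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$ be the radical of $L^0$. We begin the series with $L$, $L^0$, the preimage of the center of $L^0/R$, and $R$. We continue with the closed derived series of $R$, whose quotients are connected and abelian. We refine each of these by its maximal torus, and then by a maximal chain of $L$-invariant subtori. It remains to consider a torus quotient $Q=N/N'$ of this series. Here $N$ and $N'$ are connected and solvable, and the image $\Omega$ of $L$ in $\GL(\pi_1(Q))$ acts irreducibly on $\pi_1(Q)\otimes\bQ$. We must show that $\Omega$ is finite.

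Let $T$ be a maximal compact subgroup of $N$. It is a torus, it is unique up to conjugacy in $N$, and $\pi_1(T)=\pi_1(N)$, see \cite[Chapter XV]{Hoc65}. As $N'$ is connected, $\pi_1(T)\to\pi_1(Q)$ is onto. Let $l\in L$. Multiplying $l$ by an element of $N$ does not change its action on $Q$, so we may assume that $l$ normalizes $T$. Suppose that $l$ has an eigenvalue on $\pi_1(T)\otimes\bQ$ which is not a root of unity, with minimal polynomial $p$. Then the rational subspace $\ker p(l)$ defines an ergodic torus, which is excluded. Hence all the eigenvalues of all the elements of $\Omega$ are roots of unity.

The traces of the elements of $\Omega$ are therefore integers of absolute value at most $\dim Q$. The $\bQ$-algebra spanned by $\Omega$ is semisimple, by irreducibility, so the trace form is non-degenerate on it. An element of $\Omega$ is thus determined by the traces of its products with a basis chosen in $\Omega$. So $\Omega$ is finite.
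\end{proof}

\begin{proof}[Proof of $(1)\Rightarrow(2)$]
Let $\Gamma\acts X$ satisfy (P) and let $c:\Gamma\times X\to L$ be a cocycle. We show by induction on $i$ that $c$ is cohomologous to a cocycle which is independent of $x$ modulo $N_i$. Assume that $c$ has this property. Since maps to $L/N_{i+1}$ lift to $L$, for the next step we may assume that $N_{i+1}$ is trivial. Put $N=N_i$ and write $c(\gamma,x)=b(\gamma,x)n_\gamma$, with $b(\gamma,x)\in N$.

In cases (a) and (b), $c$ untwists by Lemma~\ref{lem:sin}.

In case (c), conjugation by $n_\gamma$ defines a linear representation of $\Gamma$ on $N$, for which $b$ is a cocycle modulo constants. Conjugating $c$ by $f:X\to N$ replaces $b$ by $b-\partial f$. So $c$ untwists by Proposition~\ref{prop:aff}.

In case (d), let $\mathfrak n$ be the Lie algebra of $N$, and let $\bar c$ be the image of $c$ in the real algebraic group $\Aut(\mathfrak n)$. The adjoint representation identifies $N$ with the identity component of $\Aut(\mathfrak n)$. By Theorem~\ref{thm:lin} and Lemma~\ref{lem:open}, after conjugating $c$ by an $N$-valued map, $\bar c$ is independent of $x$. Then $c(\gamma,x')c(\gamma,x)^{-1}$ lies in $N$ and acts trivially on $\mathfrak n$. Hence it is trivial.
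\end{proof}

The implication $(2)\Rightarrow(3)$ is clear, taking $\Lambda=F_2$ and $H=\bZ$.

\begin{proof}[Proof of $(3)\Rightarrow(1)$]
Assume that $l\in L$ normalizes a non-trivial torus $T$ and acts ergodically on it. Write $F_2=\langle g_1,g_2\rangle$ and $\bZ=\langle h\rangle$, and let $X=[0,1]^{F_2\times\bZ}$. The transformation $h$ of $X$ is a Bernoulli shift with non-atomic base, so every Bernoulli shift of $\bZ$ is a factor of it. By Katznelson's theorem \cite{Kat71}, an ergodic automorphism of a torus is isomorphic to a Bernoulli shift. Hence there is a map $\pi:X\to T$, whose law is the Haar measure, such that $\pi(hx)=l\pi(x)l^{-1}$. Put
\[ c(g_1,x)=\pi(x),\qquad c(g_2,x)=e,\qquad c(h,x)=l. \]
We have $c(h,g_ix)c(g_i,x)=c(g_i,hx)c(h,x)$ for $i=1,2$, so these formulas extend to a cocycle of $F_2\times\bZ$.

Suppose that $c^\phi=\rho$ is a homomorphism. Then $\phi(g_2x)=\phi(x)\rho(g_2)^{-1}$. The group $\langle g_2\rangle$ is weakly mixing on $X$ and $L$ has a right invariant metric, so $\phi$ is constant by Lemma~\ref{lem:metric}. Then $\pi=c(g_1,\cdot)$ is constant, a contradiction.
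\end{proof}

\section{Bernoulli shifts} \label{sec:bern}

Let $L$ be as in Corollary~\ref{cor:bern}. We pass from a wq-normal subgroup to the whole group, and from a non-atomic base to an arbitrary one, by the arguments of \cite{Pop07}. The following lemma replaces the bi-invariant metric used there.

\begin{lemma} \label{lem:twosided}
Let $\Delta\acts Z$ be weakly mixing and let $\rho_1,\rho_2:\Delta\to L$ be homomorphisms. Every map $u:Z\to L$ with $u(\delta z)=\rho_1(\delta)u(z)\rho_2(\delta)^{-1}$ for all $\delta$ is constant.
\end{lemma}

\begin{proof}
For $L=\mathbf G(k)$ this is Corollary~\ref{cor:linear}, applied to a space of matrices. In the Lie case, take the series of Lemma~\ref{lem:series}. The map $w(z,z')=u(z)u(z')^{-1}$ is equivariant for conjugation by $\rho_1$. Assume that it takes values in $N_i$. Its image in $N_i/N_{i+1}$ is then constant. In cases (a) and (b) this follows from Lemma~\ref{lem:metric}. In case (c) it follows from Corollary~\ref{cor:linear}, and likewise in case (d), using the adjoint representation. Since $w(z,z')w(z',z'')=w(z,z'')$, the constant is trivial. So $w$ takes values in $N_{i+1}$, and by induction $w=e$.
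\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bern}]
Let $H$ be the given wq-normal subgroup and $\Lambda$ its centralizer. Put $X=X_0^\Gamma$ and let $c:\Gamma\times X\to L$ be a cocycle.

Assume first that $X_0$ is non-atomic. Then $\Lambda H\acts X$ satisfies (P). By Theorem~\ref{thm:lin} or Theorem~\ref{thm:lie}, we may assume that the subgroup
\[ \Delta=\{\gamma\in\Gamma\mid c(\gamma,\cdot)\text{ is constant}\} \]
contains $H$. Write $\rho$ for the homomorphism $c|_\Delta$. Let $\gamma$ be such that $\Delta_0=\Delta\cap\gamma^{-1}\Delta\gamma$ is infinite. Then $\Delta_0$ is mixing on $X$, and
\[ c(\gamma,\delta x)=\rho(\gamma\delta\gamma^{-1})\,c(\gamma,x)\,\rho(\delta)^{-1}\qquad(\delta\in\Delta_0). \]
By Lemma~\ref{lem:twosided}, $\gamma\in\Delta$. As $H$ is wq-normal, $\Delta=\Gamma$.

For a general base put $Y=[0,1]^\Gamma$. Then $X\times Y$ is a Bernoulli shift with non-atomic base, so $c(\gamma,x)=\phi(\gamma x,\gamma y)\rho(\gamma)\phi(x,y)^{-1}$ for some map $\phi$ and some homomorphism $\rho$. The map $w(x,y,y')=\phi(x,y)^{-1}\phi(x,y')$ is equivariant for conjugation by $\rho$, so it is constant by Lemma~\ref{lem:twosided}. The constant is trivial, because $w(x,y,y')w(x,y',y'')=w(x,y,y'')$. Thus $\phi$ does not depend on $y$, and $c$ untwists over $X$.
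\end{proof}

We finish by checking the examples of the introduction. In a non-amenable product of two infinite groups, one factor is non-amenable, and the other is an infinite normal subgroup commuting with it.

Next, let $\Gamma$ have a normal subgroup generated by elements of infinite order whose commutation graph is connected. Each of these elements generates a wq-normal subgroup of $\Gamma$. So Corollary~\ref{cor:bern} applies as soon as one of them has a non-amenable centralizer. This is the case for the non-separating Dehn twists of a closed orientable surface of genus at least $2$. For $n\geq 4$, it is also the case for the elementary matrices in $\SL_n(\bZ)$ and for the Nielsen transvections in $\Aut(F_n)$.

\begin{thebibliography}{Hoc65}

\bibitem[AM12]{AM12}
Hiroshi Ando and Yasumichi Matsuzawa.
\newblock On Polish groups of finite type.
\newblock {\em Publ. Res. Inst. Math. Sci.}, 48:389--408, 2012.

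\bibitem[BF13]{BF13}
Uri Bader and Alex Furman.
\newblock Algebraic representations of ergodic actions and super-rigidity.
\newblock arXiv:1311.3696, 2013.

\bibitem[Dix77]{Dix77}
Jacques Dixmier.
\newblock {\em $C^*$-algebras}.
\newblock North-Holland, Amsterdam, 1977.

\bibitem[FM09]{FM09}
Alex Furman and Nicolas Monod.
\newblock Product groups acting on manifolds.
\newblock {\em Duke Math. J.}, 148:1--39, 2009.

\bibitem[Fur07]{Fur07}
Alex Furman.
\newblock On Popa's cocycle superrigidity theorem.
\newblock {\em Int. Math. Res. Not.}, Art. ID rnm073, 2007.

\bibitem[Hoc65]{Hoc65}
Gerhard Hochschild.
\newblock {\em The structure of Lie groups}.
\newblock Holden-Day, San Francisco, 1965.

\bibitem[Kat71]{Kat71}
Yitzhak Katznelson.
\newblock Ergodic automorphisms of $T^n$ are Bernoulli shifts.
\newblock {\em Israel J. Math.}, 10:186--195, 1971.

\bibitem[KL16]{KL16}
David Kerr and Hanfeng Li.
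\newblock {\em Ergodic theory: independence and dichotomies}.
\newblock Springer, Cham, 2016.

\bibitem[Mil17]{Mil17}
James S. Milne.
\newblock {\em Algebraic groups}.
\newblock Cambridge University Press, Cambridge, 2017.

\bibitem[MS80]{MS80}
Calvin C. Moore and Klaus Schmidt.
\newblock Coboundaries and homomorphisms for non-singular actions and a problem of H.~Helson.
\newblock {\em Proc. London Math. Soc. (3)}, 40:443--475, 1980.

\bibitem[NV26]{NV26}
Sergiu Novac and Stefaan Vaes.
\newblock Outer automorphism groups of III$_1$ factors.
\newblock arXiv:2612.03926, 2026.

\bibitem[Pop07]{Pop07}
Sorin Popa.
\newblock Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups.
\newblock {\em Invent. Math.}, 170:243--295, 2007.

\bibitem[Pop08]{Pop08}
Sorin Popa.
\newblock On the superrigidity of malleable actions with spectral gap.
\newblock {\em J. Amer. Math. Soc.}, 21:981--1000, 2008.

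\bibitem[PS12]{PS12}
Jesse Peterson and Thomas Sinclair.
\newblock On cocycle superrigidity for Gaussian actions.
\newblock {\em Ergodic Theory Dynam. Systems}, 32:249--272, 2012.

\bibitem[Sch80]{Sch80}
Klaus Schmidt.
\newblock Asymptotically invariant sequences and an action of $\mathrm{SL}(2,\mathbb Z)$ on the 2-sphere.
\newblock {\em Israel J. Math.}, 37:193--208, 1980.

\bibitem[TD20]{TD20}
Robin D. Tucker-Drob.
\newblock Invariant means and the structure of inner amenable groups.
\newblock {\em Duke Math. J.}, 169:2571--2628, 2020.

\bibitem[Zim76]{Zim76}
Robert J. Zimmer.
\newblock Extensions of ergodic group actions.
\newblock {\em Illinois J. Math.}, 20:373--409, 1976.

\bibitem[Zim84]{Zim84}
Robert J. Zimmer.
\newblock {\em Ergodic theory and semisimple groups}.
\newblock Birkh\"auser, Basel, 1984.

\end{thebibliography}

\end{document}
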